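\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\meas}{meas}
\renewcommand{\Im}{\operatorname{Im}}

\title[Many small gaps without the Riemann Hypothesis]{Many small gaps between zeros of the Riemann zeta-function, without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riemann zeta-function, gaps between zeros, resonance method, zero-density estimates}
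\subjclass{Primary 11M26; Secondary 11M06}

\begin{document}

\begin{abstract}
We prove unconditionally that a positive proportion of the gaps between consecutive zeros of the Riemann zeta-function are at most $0.55$ times the mean spacing. For every $\phi>1/2$ we prove, also unconditionally, that at least $T^{1/2}$ gaps up to height $T$ are at most $\phi$ times the mean spacing. A form of the density hypothesis, in place of the Riemann Hypothesis, gives a positive proportion for every such $\phi$.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Write $\rho=\beta+i\gamma$ for the nontrivial zeros of $\zeta$, and list their positive ordinates with multiplicity as $\gamma_1\le\gamma_2\le\cdots$. Up to height $T$ there are $N(T)\sim\frac{T}{2\pi}\log T$ of them. The existence of small gaps is measured by
\[
\mu=\liminf_{n\to\infty}\frac{(\gamma_{n+1}-\gamma_n)\log\gamma_n}{2\pi},
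\]
and their frequency by
\[
N(T;\phi)=\#\Big\{n:\ \gamma_{n+1}\le T,\ \ \gamma_{n+1}-\gamma_n\le\frac{2\pi\phi}{\log T}\Big\}.
\]
One expects that $N(T;\phi)\gg_\phi N(T)$ for every $\phi>0$, and in particular that $\mu=0$.

On the Riemann Hypothesis (RH), Montgomery \cite{Mo} obtained $\mu\le0.68$, and Montgomery and Odlyzko \cite{MO} obtained $\mu<0.5179$. Refinements of the latter method, from \cite{CGG} to \cite{Pr}, reached $0.515396$. Inoue \cite{In} combined the two methods and proved $\mu<0.50895$. Bondarenko and Heap \cite{BH} and, independently, Durkan and Pearce-Crump \cite{DPC} have since proved $\mu\le1/2$. As observed in \cite{DPC}, this bound holds without RH, because a zero $\rho$ off the critical line has the same ordinate as $1-\bar\rho$. That observation does not say how many small gaps there are, since exceptions to RH might be very sparse.

On RH, the estimate $N(T;\phi)\gg N(T)$ was proved for $\phi\ge0.77$ in \cite{CGGGH}, for $\phi>0.6039$ by pair correlation in \cite{BGMM}, and for every $\phi>1/2$ in \cite{DPC}. Unconditionally, Selberg and Fujii obtained it for some $\phi<1$ (see \cite[\S9.26]{Ti}), and an explicit value extremely close to $1$ was given in \cite{STT}. The distribution of small gaps is also the subject of a recent preprint of Lamzouri \cite{La}, whose numerical results we have not been able to compare with ours.

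Our main result needs no hypothesis.

\begin{theorem}\label{thm:main}
\textup{(i)} For all large $T$, we have $N(T;0.55)\gg N(T)$.

\textup{(ii)} For every $\phi>1/2$ and all $T\ge T_0(\phi)$, we have $N(T;\phi)\ge T^{1/2}$.
\end{theorem}

Part (ii) contains the bound $\mu\le1/2$, and hence Inoue's theorem. The constant in part (i) is smaller than the one that pair correlation has given on RH.

We can also weaken the hypothesis of the positive-proportion theorem of \cite{DPC} in its whole range. Let $N(\sigma,T)$ count the zeros with $\beta\ge\sigma$ and $0<\gamma\le T$.

\begin{theorem}\label{thm:density}
Let $0<c\le2$, and suppose that
\begin{equation}\label{eq:density}
N(\sigma,T)\ll T^{1-c(\sigma-1/2)}\log T\qquad\text{uniformly for }\tfrac12<\sigma\le\tfrac34.
\end{equation}
Then $N(T;\phi)\gg_\phi N(T)$ for every $\phi>2/(2+c)$ and all large $T$. In particular, the density hypothesis in the form $N(\sigma,T)\ll T^{2(1-\sigma)}\log T$ gives this for every $\phi>1/2$.
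\end{theorem}

Selberg \cite{Se} proved \eqref{eq:density} with $c=1/4$ and Jutila \cite{Ju} with any $c<1$. Conrey \cite{Co} announced it for any $c<8/7$, which corresponds to $\phi>7/11$. Even the slope $4/3$ of Ingham's exponent at $\sigma=1/2$ would give only $\phi>3/5$. To deduce Theorem \ref{thm:main}(i) in this way one would need $c>18/11$, so its proof takes another route.

Two limitations should be stated. We do not prove $\mu<1/2$. For $1/2<\phi<0.55$, we do not obtain a positive proportion unconditionally. As in \cite{In,BH,DPC}, gaps of length zero are counted.

\section{\textbf{Overview of the method}}

Put $L=\log T$, $\alpha_n=(\log n)/L$ and $e(x)=e^{2\pi ix}$. Let $\EE_T$ denote the average over $t\in[T/3,2T/3]$. For a Dirichlet polynomial with coefficients $f(n)$, which may depend on $T$, we write
\[
F(x)=\sum_n\frac{f(n)}{n^{1/2+it}}\,e(\alpha_nx),\qquad F=F(0),\qquad \|F\|^2=\sum_n\frac{|f(n)|^2}{n}.
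\]
Fix $0<\theta<1$ and a small $\eta>0$. We always let $T\to\infty$ before $\eta\to0$. An integer is \emph{rough} if it has no prime factor $\le T^\eta$, and $\varrho$ is the indicator function of the rough integers. Our resonator is
\[
M=\sum_{n\le T^\theta}\frac{\mu(n)\varrho(n)}{n^{1/2+it}},
\]
where $\mu(n)$ is the M\"obius function. We put $\kappa=e^{-C_0}/\eta$, where $C_0$ is Euler's constant.

If all normalized gaps exceed $\phi$, then a quotient of two values of $\zeta$, taken $\phi$ mean spacings apart, lies in a half-plane. Testing this against a M\"obius resonator is the idea of \cite{BH} and \cite{DPC}. It gives a contradiction when
\[
I(\phi,\theta)=\int_0^\theta\sin\big(\pi\phi(1+2\alpha)\big)\,d\alpha
=\frac{\sin(\pi\phi\theta)\sin(\pi\phi(1+\theta))}{\pi\phi}
\]
is negative. The restriction to rough integers is also taken from \cite{DPC}.

Suppose now that only \emph{almost} all gaps exceed $\phi$, and that RH may fail. The half-plane property then holds, approximately, for typical $t$. The mean value theorem averages over all $t$, and a few zeros off the line could put much of the mean square of $M$ on a set of density zero. We measure this part by
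\[
\tail(F)=\lim_{\eps\to0}\ \limsup_{T\to\infty}\ \sup_{\meas\mathcal E\le\eps T}\big(\EE_T[\,|F|^2\one_{\mathcal E}]\big)^{1/2}.
\]
Here $T$ may be restricted to a sequence. The first step shows that the tail is the only obstruction.

\begin{theorem}\label{thm:criterion}
Let $0<\phi,\theta<1$. Suppose that $N(T;\phi)=o(N(T))$ as $T\to\infty$ through some sequence. Then, along that sequence,
\[
\tail(M)^2\ge\kappa\big(-I(\phi,\theta)-O(\sqrt\eta)\big).
\]
\end{theorem}

The second step bounds the tail from above.

\begin{proposition}\label{prop:uncond}
Let $\theta=5/6$. For all sufficiently small $\eta$, we have $\tail(M)^2\le0.0148\,\kappa$.
\end{proposition}

\begin{proposition}\label{prop:density}
Let $0<2\theta<c\le2$. If \eqref{eq:density} holds along a sequence of $T$, then $\tail(M)=0$ along that sequence.
\end{proposition}

For Proposition \ref{prop:uncond} we do not try to show that zeros off the line are rare. We sort the terms of $M$ by the sizes of their prime factors. For most configurations, H\"older's inequality and the fourth moment of $\zeta$ give a bounded moment of order greater than $2$, which rules out a tail. The remaining configurations have small total weight, and we give them up. This resembles the discarding of regions in Harman's sieve \cite{Ha}.

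We now deduce the results of the introduction.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:density}]
If Theorem \ref{thm:main}(i) fails, then $N(T;0.55)=o(N(T))$ along a sequence. We have
\[
-I\big(0.55,\tfrac56\big)=\frac{\sin(\pi/120)\cos(\pi/24)}{0.55\,\pi}=0.01502\ldots>0.0148 .
\]
So Theorem \ref{thm:criterion} contradicts Proposition \ref{prop:uncond} when $\eta$ is small.

In the other assertions we may assume $\phi<1$. If $\phi>2/(2+c)$, choose $\theta<c/2$ with $\phi(1+\theta)>1$. Then $I(\phi,\theta)<0$. By Theorem \ref{thm:criterion} and Proposition \ref{prop:density}, there is no sequence along which both \eqref{eq:density} and $N(T;\phi)=o(N(T))$ hold. This proves Theorem \ref{thm:density}.

Finally, let $\phi>1/2$ and suppose that $N(T;\phi)<T^{1/2}$ along a sequence. Every zero off the line is an endpoint of a gap of length zero. Hence $N(\sigma,T)\le2T^{1/2}\le2T^{2(1-\sigma)}$ for $1/2<\sigma\le3/4$. Thus \eqref{eq:density} holds along the sequence with $c=2$, which we have just excluded.
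\end{proof}

\begin{remark}
We stop at $\theta=5/6$ because only four exceptional configurations occur up to that point, and their weight can be bounded by hand. The first one, two prime factors between $T^{1/3}$ and $T^{1/2}$, appears at $\theta=2/3$. To reach every $\phi>1/2$ by this argument, one would need in particular the uniform integrability of fourth powers of prime sums of these lengths. We do not know how to prove that.
\end{remark}

\section{\textbf{Auxiliary results on Dirichlet polynomials}}

\subsection{Mean values and rough integers}
If $F$ has length $N$, the mean value theorem \cite[Theorem 9.1]{IK} gives
\begin{equation}\label{eq:mvt}
\EE_T|F(x)|^2=(1+O(N/T))\|F\|^2\qquad(x\in\RR).
\end{equation}
The tail is a seminorm. It is at most $\limsup\|F\|$ when $N=o(T)$. By H\"older's inequality, it vanishes if $\EE_T|F|^p$ is bounded for some $p>2$.

By Buchstab's theorem \cite[\S7.2]{MV}, the sum $\sum_{n\le T^x}\varrho(n)/n$ tends to $1+\int_0^{x/\eta}\omega_B(v)\,dv$. Here Buchstab's function $\omega_B$ vanishes on $[0,1)$ and satisfies $\omega_B(v)=e^{-C_0}+O(e^{-v})$. Thus
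\begin{equation}\label{eq:rough}
\sum_{n\le T^x}\frac{\varrho(n)}{n}=\kappa x+O(1)\qquad(0\le x\le1,\ T\ge T_0(\eta)),
\end{equation}
with an absolute implied constant. The integers that are not squarefree contribute $O_\eta(T^{-\eta})$. The measures $\sum_{n\le T^\theta}\mu(n)^2\varrho(n)n^{-1}\delta_{\alpha_n}$ therefore converge weakly to a measure $\nu$ on $[0,\theta]$ with no atom at $\theta$. Partial integration gives
\begin{equation}\label{eq:nu}
\nu(\RR)=\kappa\theta+O(1),\qquad
\int\sin\big(\pi\phi(1+2\alpha)\big)\,d\nu(\alpha)=\kappa I(\phi,\theta)+O(1).
\end{equation}

\subsection{Sums over primes}
For a bounded, piecewise continuous function $u$ on $(0,1)$, put
\[
P_u=\sum_{p<T}\frac{\alpha_p\,u(\alpha_p)}{p^{1/2+it}} .
\]
On polynomials of length at most $T^\theta$, let $\cP_u$ be multiplication by $P_u$ followed by deletion of the terms with $n>T^\theta$. These operators commute.

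\begin{lemma}\label{lem:operator}
With respect to $\|\cdot\|$, the operator $\cP_u$ has norm at most $\|u\|_{L^2(0,\theta)}+o(1)$.
\end{lemma}

\begin{proof}
Since $\sum_{p\mid n}\alpha_p\le1$, Cauchy's inequality gives
\[
\Big|\sum_{p\mid n}\alpha_pu(\alpha_p)f(n/p)\Big|^2\le\sum_{p\mid n}\alpha_p|u(\alpha_p)f(n/p)|^2 .
\]
Divide by $n$ and sum. By Mertens' theorem, $\sum_{p\le T^\theta}\alpha_p|u(\alpha_p)|^2/p\to\int_0^\theta|u|^2$.
\end{proof}

Let $n=p_1\cdots p_k\le T^\theta$ be rough, with $p_1>\dots>p_k$. Its \emph{pattern} is $(a_1,\dots,a_k)=(\alpha_{p_1},\dots,\alpha_{p_k})$, and $k\le1/\eta$. A \emph{step polynomial} is a Dirichlet polynomial supported on such $n$, whose coefficient is a bounded function of the pattern that does not depend on $T$. For each $k$, this function must be constant on the open cells cut out by some finite set of hyperplanes. For example, $M$ is a step polynomial.

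\begin{lemma}\label{lem:step}
Let $F$ be a step polynomial and let $\eps>0$. There is a fixed linear combination $F'$ of products $P_{u_1}\cdots P_{u_k}$, with $u_i\in C_c^\infty(\eta,\theta)$, such that $\limsup\|F-F'\|<\eps$. For each product, $\supp u_1\times\dots\times\supp u_k$ lies in one open cell on which the coefficient of $F$ is nonzero.
\end{lemma}

\begin{proof}
By Mertens' theorem, the patterns with $k$ entries, weighted by $1/n$, have limiting distribution $da_1\cdots da_k/(a_1\cdots a_k)$ on the polytope $a_1>\dots>a_k>\eta$, $\sum a_i<\theta$. Fill each cell, up to a set of small measure, with finitely many disjoint closed boxes. Then approximate the indicator of each side from inside by a smooth function $\alpha u_i(\alpha)$.
\end{proof}

\subsection{Sums over zeros}
Write $\check u(z)=\int u(\alpha)e(\alpha z)\,d\alpha$. For $v\in C_c^\infty(\RR)$, the convolution $\check v*F$ in the variable $x$ has coefficients $v(\alpha_n)f(n)$. Put
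\[
z_\rho=\frac{L}{2\pi}\big(t-\gamma+i(\beta-\tfrac12)\big).
\]
Let $u\in C_c^\infty(0,1)$ be supported in $(0,a]$, and let $x$ be fixed. The explicit formula for $\sum_n\Lambda(n)u(\alpha_n)e(\alpha_nx)n^{-1/2-it}$ reads
\begin{equation}\label{eq:explicit}
-P_u(x)=\sum_\rho\check u(x-z_\rho)+r_T,
\end{equation}
where $r_T\ll1$ and $\EE_T|r_T|^2\to0$. Indeed, the pole and the trivial zeros contribute $o(1)$ by repeated partial integration. The higher prime powers contribute $O(1)$ pointwise and $O(L^{-2})$ in mean square. Partial integration also gives, for every $A$,
\begin{equation}\label{eq:kernel}
\check u(x-z_\rho)\ll_{A,u,x}T^{a|\beta-1/2|}(1+L|t-\gamma|)^{-A}.
\end{equation}
In particular, the zeros with $\gamma\notin(0,T]$ can be absorbed into $r_T$.

We use two classical unconditional estimates. The first is Selberg's bound $N(\sigma,T)\ll T^{1-(\sigma-1/2)/4}L$ for $1/2\le\sigma\le1$ \cite[Theorem 9.19(C)]{Ti}. It implies
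\begin{equation}\label{eq:selberg}
\sum_{0<\gamma\le T}T^{|\beta-1/2|/5}\ll TL .
\end{equation}
The second is Fujii's bound \cite[\S9.25]{Ti} for $S(t)=\pi^{-1}\arg\zeta(\frac12+it)$:
\begin{equation}\label{eq:fujii}
\int_0^T|S(t+h)-S(t)|^{2k}\,dt\ll_kT\big(\log(3+hL)\big)^k\qquad(0\le h\le1).
\end{equation}

\section{\textbf{A lower bound for the tail}}

In this section we prove Theorem \ref{thm:criterion}. The parameter $T$ runs through a sequence with $N(T;\phi)=o(N(T))$. We pass to a limit in law, which ignores all sets of density zero. Limiting point processes of zeros are used, for example, in \cite{LR}.

\subsection{The limit process}
Call a zero with $0<\gamma\le T$ \emph{bad} if it is an endpoint of a gap counted by $N(T;\phi)$, and \emph{good} otherwise. There are $o(TL)$ bad zeros, and all good zeros lie on the critical line. So $\Gamma_T=\{z_\rho:\rho\text{ good}\}$ is a random subset of $\RR$ whose points are at least $\phi$ apart.

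Such sets form a compact space in the vague topology. The random functions $M(\cdot)$ are tight in $C(\RR)$, because $M(x)$ and $M'(x)$ have bounded mean squares. After passing to a subsequence, $(\Gamma_T,M(\cdot))$ converges in law to a pair $(\Gamma,\bM(\cdot))$. The limit is stationary, since translation by $x$ amounts to replacing $t$ by $t-2\pi x/L$. For $u\in C_c^\infty(\RR)$, put
\[
S_u(x)=\sum_{y\in\Gamma}\check u(x-y).
\]
This is a bounded stationary process, because $\Gamma$ is $\phi$-separated. We again omit the argument when $x=0$.

\begin{lemma}\label{lem:limit}
\textup{(i)} As $H\to\infty$, we have $H^{-1}\#(\Gamma\cap[0,H])\to1$ in mean square.

\textup{(ii)} Let $X$ be built from $\bM$ and finitely many $S_u$ with $u\in C_c^\infty(0,1)$, by finitely many linear combinations, products, translations and convolutions with Schwartz functions. Let $X_T$ be built in the same way from $M$ and the $-P_u$. Then $X_T\to X$ in law. In particular,
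\begin{equation}\label{eq:fatou}
\EE|X|^2\le\liminf\EE_T|X_T|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $H$, the expected number of bad zeros with $0\le t-\gamma\le2\pi H/L$ is $o(1)$. The Riemann--von Mangoldt formula, \eqref{eq:fujii} and Fatou's lemma give
\[
\EE\,|\#(\Gamma\cap[0,H])-H|^2\ll\log(3+H).
\]
This proves (i).

For (ii), we use \eqref{eq:kernel} and the subadditivity of $y\mapsto y^{1/10}$ to get
\[
\EE_T\Big|\sum_{\rho\text{ bad}}\check u(x-z_\rho)\Big|^{1/10}\ll\frac1{TL}\sum_{\rho\text{ bad}}T^{|\beta-1/2|/10}.
\]
The right side is $o(1)$ by Cauchy's inequality and \eqref{eq:selberg}. By \eqref{eq:explicit}, it follows that $P_u(x)+\sum_{y\in\Gamma_T}\check u(x-y)\to0$ in probability. The last sum is a continuous function of the separated set $\Gamma_T$. The functions $-P_u(\cdot)$ are tight, so they converge in law to $S_u(\cdot)$, jointly with $(\Gamma_T,M(\cdot))$.

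Let $F$ be $M$ or one of the $P_u$. By \eqref{eq:mvt} for $F$ and $F'$, the mean of $\sup_{[j,j+1]}|F|^2$ is bounded uniformly in $j$ and $T$. Hence $\sup_x|F(x)|/(1+|x|)$ is bounded in mean square. The listed operations preserve locally uniform convergence under a common polynomial bound, and (ii) follows.
\end{proof}

A square-integrable stationary process $X$ has a spectral measure $\nu_X$, defined by $\EE[X(x)\overline{X(0)}]=\int e(\alpha x)\,d\nu_X(\alpha)$. Its support is the \emph{spectrum} of $X$. We use the following standard facts about processes on our probability space.
\begin{itemize}
\item Convolution with $\check v$ acts as the spectral multiplier $v$.
\item Processes with disjoint spectra are orthogonal.
\item If bounded processes have spectra in $[a,\infty)$ and $[a',\infty)$, their product has spectrum in $[a+a',\infty)$.
\end{itemize}
The spectrum of $S_u$ lies in $\supp u$.

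\begin{lemma}\label{lem:loss}
The measure $\nu-\nu_{\bM}$ is nonnegative, and its total mass is at most $\tail(M)^2$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:fatou} and \eqref{eq:mvt} to $\check v*M$ gives $\int|v|^2d\nu_{\bM}\le\int|v|^2d\nu$ for all $v\in C_c^\infty(\RR)$. This is the first assertion. Next,
\[
\EE_T|M|^2\le\EE_T\min(|M|^2,V^2)+\EE_T\big[|M|^2\one_{|M|>V}\big],
\]
and the set where $|M|>V$ has measure $O(\kappa T/V^2)$. Let $T\to\infty$ and then $V\to\infty$. We obtain $\nu(\RR)\le\nu_{\bM}(\RR)+\tail(M)^2$.
\end{proof}

\subsection{The half-plane inequality}
Put $b(\alpha)=(1-e(-\phi\alpha))/\alpha$. This is a smooth function with $|b|\le2\pi$.

\begin{lemma}\label{lem:positive}
Let $R$ be a bounded random variable and let $\eps>0$. There is $b_*\in C_c^\infty(0,\infty)$ such that $\|b_*-b\|_{L^2(0,1)}<\eps$ and
\[
\Im\Big(e^{i\pi\phi}\,\EE\big[\exp(S_{b_*})|R|^2\big]\Big)>-\eps .
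\]
\end{lemma}

\begin{proof}
Choose $K\in C_c^\infty(\RR)$ with $K(0)=1$, $\check K\ge0$ and $\|Kb-b\|_{L^2(0,1)}<\eps/2$. This can be arranged by dilating a fixed function. Put
\[
Y=\frac1{2\pi i}S_{Kb}=\sum_{y\in\Gamma}\int_0^\phi\check K(-y-x)\,dx .
\]
The intervals $[y,y+\phi)$ are disjoint, so $0\le Y\le1$.

Let $\chi\in C_c^\infty(-2,2)$ be real and even, with $\chi=1$ on $[-1,1]$. For $j\ge0$, define
\[
b_j(\alpha)=K(\alpha)b(\alpha)\big(1-\chi(2^j\alpha)\big)\one_{\alpha>0}.
\]
Combining positive and negative frequencies gives $\Im S_{b_j}=\pi(Y-Y_j)$, where $Y_j$ is obtained from $Y$ by the multiplier $\chi(2^j\alpha)$. As $j\to\infty$, $Y_j$ converges in mean square to the translation-invariant part of $Y$. By the mean ergodic theorem and Lemma \ref{lem:limit}(i), that part is the constant $\phi$.

The function $u_j=b_{j+1}-b_j$ is supported in $[2^{-j-1},2^{1-j}]$ and satisfies $u_j^{(r)}\ll_r2^{jr}$. Hence $\check u_j(x)\ll2^{-j}(1+2^{-j}|x|)^{-2}$, and separation gives $S_{u_j}\ll1$ uniformly in $j$. If $2^j>4k$, then $P_{u_j}^k$ has length at most $T^{1/2}$. In this case \eqref{eq:fatou} and \eqref{eq:mvt} give
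\[
\EE|S_{u_j}|^{2k}\le k!\Big(\int\alpha|u_j(\alpha)|^2d\alpha\Big)^k\le(Ck4^{-j})^k .
\]
It follows that $Z=|S_{b_0}|+\sum_{j\ge0}|S_{u_j}|$ satisfies $(\EE Z^{2k})^{1/2k}\ll\log(2k)$. Thus $\EE e^Z<\infty$.

Therefore $S_{b_j}$ converges almost surely to a limit $Q$, and
\[
\pi\phi+\Im Q=\pi Y\in[0,\pi].
\]
So $\Im e^{i\pi\phi+Q}\ge0$. By dominated convergence, $b_*=b_j$ has the required properties when $j$ is large.
\end{proof}

\subsection{The M\"obius resonator}

\begin{lemma}\label{lem:resonance}
We have $\int\sin(\pi\phi(1+2\alpha))\,d\nu_{\bM}(\alpha)\ge-O(\kappa\sqrt\eta)$.
\end{lemma}

\begin{proof}
Put $m(\alpha)=\one_{\alpha>\eta}/\alpha$ and $m_\phi(\alpha)=m(\alpha)e(-\phi\alpha)$. The coefficients of $\exp(-\cP_m)1$ are bounded by $1$, are supported on rough integers, and equal $\mu(n)$ at the squarefree ones. Hence, in norm,
\[
M=\exp(-\cP_m)1+o(1),\qquad M(-\phi)=\exp(-\cP_{m_\phi})1+o(1).
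\]
We have $b+m_\phi=m+b\one_{(0,\eta]}$, and the last function has $L^2$ norm $O(\sqrt\eta)$. Lemma \ref{lem:operator} therefore gives
\begin{equation}\label{eq:eigen}
\limsup\big\|\exp(-\cP_b)M(-\phi)-M\big\|\ll\sqrt{\eta\kappa}.
\end{equation}

We transfer this relation to the limit. Given $\eps>0$, choose $u\in C_c^\infty(0,1)$ within $\eps$ of $m_\phi$ in $L^2(0,\theta)$. Choose $v,v_1\in C_c^\infty(-1,\theta)$ with values in $[0,1]$, such that $v=1$ on $[0,\theta-\eps]$ and $v_1=1$ on $\supp v$. The process
\[
R=\check v*\exp(S_u)
\]
is bounded and has spectrum in $[0,\theta)\cap\supp v$. Take $b_*$ from Lemma \ref{lem:positive}, and let $b'\in C_c^\infty(0,1)$ agree with $b_*$ on $(0,\theta]$. Then $(\exp S_{b_*}-\exp S_{b'})R$ has spectrum in $[\theta,\infty)$, so it is orthogonal to $R$. With $A=\check v_1*(\exp(S_{b'})R)$, we conclude that
\begin{equation}\label{eq:AR}
\Im\big(e^{i\pi\phi}\,\EE[A\overline R]\big)>-\eps .
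\end{equation}

The supports of $u$ and $b'$ stay away from $0$, so only finitely many terms of the exponential series survive the convolutions. Thus Lemma \ref{lem:limit}(ii) applies to $R$ and $A$. Their counterparts are
\[
R_T=\check v*\big(\exp(-\cP_u)1\big),\qquad A_T=\check v_1*\big(\exp(-\cP_{b'})R_T\big).
\]
Let $o_\eps(1)$ denote a quantity that tends to $0$ with $\eps$, for fixed $\eta$. Since $\nu$ has no atom at $\theta$, Lemma \ref{lem:operator} and \eqref{eq:eigen} give
\[
\limsup\|R_T-M(-\phi)\|=o_\eps(1),\qquad\limsup\|A_T-M\|\le O(\sqrt{\eta\kappa})+o_\eps(1).
\]
By \eqref{eq:fatou}, the same bounds hold for the $L^2$ norms of $R-\bM(-\phi)$ and $A-\bM$. Insert them in \eqref{eq:AR}, use $\EE|\bM|^2\ll\kappa$, and let $\eps\to0$. The result is
\[
\Im\Big(e^{i\pi\phi}\,\EE\big[\bM(0)\overline{\bM(-\phi)}\big]\Big)\ge-O(\kappa\sqrt\eta).
\]
The expectation equals $\int e(\phi\alpha)\,d\nu_{\bM}(\alpha)$, which proves the lemma.
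\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Lemma \ref{lem:loss} and \eqref{eq:nu}, the integral in Lemma \ref{lem:resonance} is at most $\kappa I(\phi,\theta)+O(1)+\tail(M)^2$. Passing to a subsequence did not increase the tail, so the theorem follows.
\end{proof}

\section{\textbf{Dirichlet polynomials with small tail}}

\subsection{Products of prime sums}
Given a pattern $(a_1,\dots,a_k)$, call a vector $\mathbf n\in\ZZ_{\ge0}^k$ \emph{feasible} if $\sum n_ia_i<1$. Call the pattern \emph{tight} if there are weights $w_i\ge0$ such that
\begin{equation}\label{eq:tight}
\sum_iw_i=1,\qquad\sum_in_iw_i\le1\quad\text{for every feasible }\mathbf n .
\end{equation}
Otherwise call it \emph{loose}. These weights are the dual variables of the fractional bin-packing problem. Only finitely many hyperplanes $\sum n_ia_i=1$ meet the region $a_i\ge\eta$, and we include them among those defining the cells. The set of feasible vectors is then constant on each cell.

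\begin{lemma}\label{lem:loose}
A step polynomial supported on loose patterns has tail $0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:step}, it suffices to treat a product $P_{u_1}\cdots P_{u_k}$ belonging to a loose cell, with $k\ge1$. Put $F_i=\max(1,|P_{u_i}|)$. If $\mathbf n$ is feasible, then $\prod P_{u_i}^{n_i}$ and all its subproducts have length at most $T$. Their coefficients are bounded and supported on rough integers. By \eqref{eq:mvt} and \eqref{eq:rough},
\[
\EE_T\prod_iF_i^{2n_i}\ll1 .
\]
Since \eqref{eq:tight} has no solution, the minimax theorem provides $\delta>0$ and probabilities $q_{\mathbf n}$ on the feasible vectors with $\sum_{\mathbf n}q_{\mathbf n}n_i\ge1+\delta$ for every $i$. H\"older's inequality gives
\[
\EE_T\prod_iF_i^{2+2\delta}\le\prod_{\mathbf n}\Big(\EE_T\prod_iF_i^{2n_i}\Big)^{q_{\mathbf n}}\ll1 .\qedhere
\]
\end{proof}

\subsection{Sums with a long variable}
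Every pattern with $a_1>1/2$ is tight. To remove these patterns we need a mollified fourth moment with no loss of logarithms. Fix a real $\psi\in C_c^\infty(-1,1/100)$ with $\psi=1$ on $[0,1/200]$. Put
\[
D(s)=\sum_d\lambda_dd^{-s},\qquad
\lambda_d=\begin{cases}\mu(d)\psi(\alpha_d)&\text{if all prime factors of $d$ are $\le T^\eta$},\\0&\text{otherwise}.\end{cases}
\]
Bounds of the following kind are standard; compare \cite{HRS}.

\begin{lemma}\label{lem:fourth}
We have $\int_{T/4}^T|\zeta D(\frac12+it)|^4\,dt\ll\eta^{-4}T$.
\end{lemma}

\begin{proof}
Let $\Phi\ge0$ be smooth, supported in $[1/5,6/5]$ and equal to $1$ on $[1/4,1]$. For shifts with $|z_j|=3^j/L$, put
\[
Z(t)=\zeta(\tfrac12+z_1+it)\zeta(\tfrac12+z_2+it)\zeta(\tfrac12+z_3-it)\zeta(\tfrac12+z_4-it).
\]
For coprime $h,k\le T^{1/50}$, the main theorem of Hughes and Young \cite{HY} gives
\[
\int\Big(\frac hk\Big)^{-it}Z(t)\Phi\Big(\frac tT\Big)dt=\sum_{r=1}^6c_r\frac{B_r(h)B_r'(k)}{\sqrt{hk}}+O\big(T^{3/4+\eps}(hk)^{7/8}\big).
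\]
We need only the following features of their explicit main terms. The numbers $c_r$ do not depend on $h,k$. Each contains four factors $\zeta(1\pm z_i\pm z_j)$ with $i\ne j$, and $c_r\ll TL^4$. Each function $B=B_r,B_r'$ is multiplicative, with $B(p)=2+O(\alpha_p+1/p)$ and $B(p^2)\ll1$ for $p\le T$.

Let $a=\lambda*\lambda$ be the coefficient sequence of $D^2$. When we expand $\int Z(t)|D(\frac12+it)|^4\Phi(t/T)\,dt$, the errors total $o(T)$. The main terms are the $c_r$ multiplied by sums
\[
\sum_{m,n}\frac{a(m)a(n)}{[m,n]}B\Big(\frac m{(m,n)}\Big)B'\Big(\frac n{(m,n)}\Big).
\]
Insert $\psi(\alpha)=\int\check\psi(\xi)e(-\xi\alpha)\,d\xi$ in each of the four factors $\lambda$. The sum becomes an integral, against $\prod_{j\le4}\check\psi(\xi_j)$, of an Euler product over $p\le T^\eta$. Put $x_j=e(-\xi_j\alpha_p)$ and $\Xi=2+\sum|\xi_j|$. The factor at $p$ is
\begin{align*}
&1+\frac{(x_1+x_2)(x_3+x_4)-(x_1+x_2)B(p)-(x_3+x_4)B'(p)}{p}+O(p^{-2})\\
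&\qquad=1-\frac4p+O\Big(\frac{\min(1,\Xi\alpha_p)}p+\frac1{p^2}\Big).
\end{align*}
The product is $\ll(\eta L)^{-4}\Xi^{O(1)}$. Since $\check\psi$ decays rapidly, the shifted moment is $O(\eta^{-4}T)$. Cauchy's integral formula in $z_1,\dots,z_4$ gives the same bound without shifts.
\end{proof}

Let $\omega(m)$ be the number of distinct prime factors of $m$. Define
\[
M_1=\sum_{\substack{lm\le T^{5/6}\\ l>T^{1/2}}}\frac{\varrho(l)\,\varrho(m)\mu(m)2^{\omega(m)}}{(lm)^{1/2+it}} .
\]

\begin{lemma}\label{lem:typeI}
We have $\tail(M_1)\ll1$, with a constant independent of $\eta$.
\end{lemma}

\begin{proof}
We first separate the variables. Given $\eps>0$, choose a finite sum
\[
\Psi(x,y)=\sum_jv_j(x)\one_{J_j}(y),
\]
where the $J_j\subset[0,1/3]$ are disjoint intervals and the $v_j\in C_c^\infty(1/2,5/6)$ take values in $[0,1]$. We arrange that $\Psi=0$ when $x+y>5/6$, and that $\Psi=1$ when $x\ge1/2+\eps$, $y\ge0$ and $x+y\le5/6-\eps$. Replace the summation conditions in $M_1$ by the weight $\Psi(\alpha_l,\alpha_m)$. This changes the coefficients by $O_\eta(1)$, and only at rough integers having a divisor $d$ with $\alpha_d$ within $\eps$ of $1/2$ or $5/6$. The change has norm at most $1$ if $\eps$ is small in terms of $\eta$.

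Next we replace $\varrho(l)$ by $\varrho^*(l)=\sum_{d\mid l}\lambda_d$. Write $n=n_0n_1$, where $n_1$ is the largest rough divisor of $n$. The coefficient at $n$ does not change if $n_0\le T^{1/200}$. Otherwise it changes by at most $3^{\omega(n_1)}|\varrho^*(n_0)|$. We have
\[
\varrho^*(n_0)=\int\check\psi(\xi)\prod_{p\mid n_0}\big(1-e(-\xi\alpha_p)\big)\,d\xi .
\]
Rankin's trick, with the factor $n_0^{1/(\eta L)}$, gives
\begin{align*}
\sum_{n_0>T^{1/200}}\frac1{n_0}\prod_{p\mid n_0}|1-e(-\xi\alpha_p)|^2
&\le e^{-1/(200\eta)}\prod_{p\le T^\eta}\Big(1+O\Big(\frac{\min(1,\xi^2\alpha_p^2)}p\Big)\Big)\\
&\ll e^{-1/(200\eta)}(2+|\xi|)^{O(1)} .
\end{align*}
Also $\sum_{n_1\le T}9^{\omega(n_1)}/n_1\ll\eta^{-9}$. By Minkowski's inequality, the second change has squared norm $\ll\eta^{-9}e^{-1/(200\eta)}\ll1$.

We are left with $\sum_jE_jC_j$, where
\[
E_j=\sum_l\frac{\varrho^*(l)v_j(\alpha_l)}{l^{1/2+it}},\qquad
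C_j=\sum_{\alpha_m\in J_j}\frac{\varrho(m)\mu(m)2^{\omega(m)}}{m^{1/2+it}} .
\]
The polynomial $C_j^3$ has length at most $T$, so $\EE_T|C_j|^6\ll_\eta1$. Mellin inversion and a shift to the critical line give
\[
E_j=\int\check v_j(x)\,(\zeta D)\Big(\frac12+it+\frac{2\pi ix}L\Big)\,dx+o(1).
\]
Here the residue at the pole is negligible by the rapid decay of $\check v_j$, and so is the range $|x|>T^{1/2}$. Lemma \ref{lem:fourth} and Minkowski's inequality show that $\EE_T|E_j|^4\ll_\eta1$. Hence $\EE_T|E_jC_j|^{12/5}\ll_\eta1$, and $\tail(E_jC_j)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:density}}
By Lemma \ref{lem:step}, it suffices to treat $F=P_{u_1}\cdots P_{u_k}$ with $\supp u_i\subset(0,a_i]$ and $\sum a_i\le\theta$. Fix $c'$ with $2\theta<c'<c$, and a small $\eps>0$. Let $\mathcal E$ be the set of $t$ within $T^\eps$ of the ordinate of a zero with $\beta\ge3/4$. By \eqref{eq:density}, $\meas\mathcal E\ll T^{1-c/4+\eps}L$.

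Since $\|F\|\ll1$, Huxley's large values theorem \cite[Chapter 9]{IK} gives
\[
\meas\{t\in[0,T]:|F|>V\}\ll\big(T^\theta V^{-2}+T^{1+\theta}V^{-6}\big)L^{O(1)}.
\]
Summing dyadically, we see that the values $|F|>T^{\theta/4+\eps}$ contribute $o(1)$ to $\EE_T|F|^2$. The remaining points of $\mathcal E$ contribute $O(T^{\theta/2-c/4+3\eps}L)=o(1)$.

To treat the complement of $\mathcal E$, put
\[
X=\sum_{0<\gamma\le T}\frac1{(1+L|t-\gamma|)^2},\qquad
Y=\sum_{\substack{0<\gamma\le T\\|\beta-1/2|<1/4}}\frac{T^{c'|\beta-1/2|}}{(1+L|t-\gamma|)^2}.
\]
All moments of $X$ are bounded, by \eqref{eq:fujii} with $h=1/L$ and Minkowski's inequality. Also $\EE_TY\ll1$, by \eqref{eq:density} and the symmetry of the zeros. For $t\notin\mathcal E$, the zeros with $|\beta-1/2|\ge1/4$ are negligible in \eqref{eq:explicit}. So \eqref{eq:kernel} and H\"older's inequality give $P_{u_i}\ll1+X^{1-a_i/c'}Y^{a_i/c'}$, and hence
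\[
F\ll(1+X)^k(1+Y)^{\theta/c'} .
\]
Thus $\EE_T[|F|^p\one_{t\notin\mathcal E}]$ is bounded for $2<p<c'/\theta$. Together with the estimate on $\mathcal E$, this gives $\tail(F)=0$.
\qed

\section{\textbf{Completion of the proof of Proposition \ref{prop:uncond}}}

Let $\theta=5/6$. For squarefree rough $n\le T^{5/6}$, put
\[
g(n)=\mu(n)+\sum_{\substack{lm=n\\ l>T^{1/2}}}(-2)^{\omega(m)} .
\]
Up to an error of norm $o(1)$, the sum $M+M_1$ is the step polynomial with coefficients $g(n)$. This decomposition is a form of Vaughan's identity. Let $G$ be the part of this step polynomial supported on tight patterns. Lemmas \ref{lem:loose} and \ref{lem:typeI} give
\begin{equation}\label{eq:reduce}
\tail(M)\le\limsup\|G\|+O(1).
\end{equation}

If $n$ has a prime factor $p>T^{1/2}$, then $l>T^{1/2}$ holds exactly when $p\mid l$. In that case $g(n)=\mu(n)+\mu(n/p)=0$. So only tight patterns with $a_1<1/2$ matter. Here and below we ignore patterns on finitely many hyperplanes, which contribute $o(1)$.

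\subsection{The tight patterns}

\begin{lemma}\label{lem:classify}
Let $n\le T^{5/6}$ have a tight pattern with $a_1<1/2$. Then one row of the following table applies, where $s=a_1+\dots+a_k$ is the sum of the $k$ largest entries.
\[
\begin{array}{c|c|l|c}
&k&\text{conditions}&|g(n)|\\\hline
\mathrm{A}&2&a_2>1/3&2\\
\mathrm{B}&3&a_3>1/4&6\\
\mathrm{C}&3&1/5<a_3<1/4,\quad 2a_1+a_3>1&4\\
\mathrm{D}&4&a_4>1-s&6
\end{array}
\]
\end{lemma}

\begin{proof}
Take weights as in \eqref{eq:tight}. Suppose that $k$ of them are positive, and let $s<5/6$ be the sum of the corresponding entries. Taking each of these entries once, and one of them twice, gives total weight greater than $1$. That vector is not feasible, so each of these entries satisfies
\[
a_i>1-s>1/6 .
\]
Hence $k\le4$. The other entries sum to less than $1-s$, so the entries of positive weight are the $k$ largest.

We repeatedly use the fact that $a_i<1/j$ implies $w_i\le1/j$ for an integer $j$. In particular all $w_i\le1/2$, so $k\ge2$. If $k=2$, then $w_2=1/2$, so $a_2>1/3$ and we are in case A. If $k=4$, we are in case D.

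Let $k=3$. If $a_3>1/4$, we are in case B. Otherwise $w_3\le1/4$. Since $2a_2<5/6-1/6$, we also have $w_2\le1/3$. If $2a_1+a_3<1$, then $2w_1+w_3\le1$, and
\[
1=w_1+w_2+w_3\le\tfrac12+\tfrac13+\tfrac18<1 .
\]
So $2a_1+a_3>1$. It follows that $a_2<5/6-(1+a_3)/2<1/4$, whence $w_2\le1/4$. This forces $(w_1,w_2,w_3)=(\frac12,\frac14,\frac14)$, and so $a_3>1/5$. We are in case C.

It remains to evaluate $g$. Write $n=p_1\cdots p_kr$. In the sum defining $g(n)$ we have $m<T^{1/3}$, so $m$ contains at most one of $p_1,\dots,p_k$. Every $m\mid r$ occurs, since $s>1/2$. If $a_i>1/3$, no multiple of $p_i$ occurs. If $s-a_i>1/2$, every $m=p_im'$ with $m'\mid r$ occurs. In each of the four cases, every $i\le k$ satisfies one of these two conditions. The number $j$ of indices satisfying the second is $0,3,2,4$ in cases A, B, C, D respectively. Since $\sum_{m'\mid r}(-2)^{\omega(m')}=\mu(r)$, we obtain
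\[
g(n)=\mu(r)\big((-1)^k+1-2j\big).
\]
This gives the last column.
\end{proof}

\subsection{Proof of Proposition \ref{prop:uncond}}
We sum over $r$ by \eqref{eq:rough}, and over $p_1,\dots,p_k$ by Mertens' theorem. This gives
\[
\limsup\|G\|^2\le\kappa(\Delta_{\mathrm A}+\Delta_{\mathrm B}+\Delta_{\mathrm C}+\Delta_{\mathrm D})+O(1),
\]
where each term is the integral
\[
|g|^2\int\Big(\frac56-s\Big)_+\frac{da_1\cdots da_k}{a_1\cdots a_k}
\]
over the corresponding region of Lemma \ref{lem:classify}, with $a_1>\dots>a_k$. We bound the denominator from below and use
\[
\int_{x_i\ge0}(h-x_1-\dots-x_k)_+\,dx=\frac{h^{k+1}}{(k+1)!}.
\]

In cases A and B this yields
\[
\Delta_{\mathrm A}\le\frac{4\cdot3^2}{2!}\cdot\frac{6^{-3}}{3!}=\frac1{72},\qquad
\Delta_{\mathrm B}\le\frac{36\cdot4^3}{3!}\cdot\frac{12^{-4}}{4!}=\frac1{1296}.
\]

In case C, use the nonnegative variables $x_1=a_1-(1-a_3)/2$, $x_2=a_2-a_3$ and $x_3=\frac32(a_3-\frac15)$. Then $s=\frac45+x_1+x_2+x_3$ and $da=\frac23dx$. Also $a_1a_2a_3\ge(1-a_3)a_3^2/2\ge2/125$. Hence
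\[
\Delta_{\mathrm C}\le16\cdot\frac{125}2\cdot\frac23\cdot\frac{30^{-4}}{4!}=\frac1{29160}.
\]

In case D, all $a_i$ exceed $1/6$. For fixed $s>4/5$, the conditions $a_i>1-s$ for $i\le4$ define a simplex of volume $(5s-4)^3/6$ in $(a_1,a_2,a_3)$. Hence
\[
\Delta_{\mathrm D}\le\frac{36\cdot6^4}{4!}\int_{4/5}^{5/6}\Big(\frac56-s\Big)\frac{(5s-4)^3}6\,ds=\frac1{12000}.
\]

The four bounds sum to less than $0.01478$. By \eqref{eq:reduce},
\[
\tail(M)^2\le0.01478\,\kappa+O(\sqrt\kappa).
\]
Since $\kappa\to\infty$ as $\eta\to0$, this proves Proposition \ref{prop:uncond}, and with it Theorem \ref{thm:main}.
\qed

\end{document}
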